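\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fL}{\mathfrak{L}}

\begin{document}
\title{Edge-disjoint Cliques in Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\ge3$. We show that there is a constant $C$ such that if $p\ge n^{-2/(q+1)}\log^C n$ and $n(1-p)\to\infty$, then with high probability $G\sim G_{n,p}$ contains $\lfloor\frac1q\sum_v\lfloor d_G(v)/(q-1)\rfloor\rfloor$ edge-disjoint copies of $K_q$. The degrees of $G$ allow no more, and the lower bound on $p$ is best possible up to the logarithmic factor. For triangles this proves a conjecture of Yuster up to a polylogarithmic factor in $p$. We also obtain $K_q$-decompositions of random regular graphs of the corresponding degree.
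\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A basic problem on random graphs is to decide whether the vertex degrees are the only obstacle to packing many edge-disjoint copies of a given graph. For Hamilton cycles the answer is yes. Frieze and Krivelevich~\cite{FK} conjectured that the binomial random graph $G\sim G_{n,p}$ contains $\lfloor\delta(G)/2\rfloor$ edge-disjoint Hamilton cycles \emph{whp}, that is, with probability tending to $1$. Knox, K\"uhn and Osthus~\cite{KKO} proved this for $\log^{50}n/n\le p\le1-n^{-1/4}\log^9n$, and the remaining cases were completed in~\cite{KS,KO}. In this paper we consider the same problem for triangles and larger cliques. Here it becomes the problem of finding designs in a sparse random host.

A \emph{$K_q$-packing} of a graph $G$ is a set of edge-disjoint copies of $K_q$ in $G$. Its \emph{leave} is the graph of uncovered edges, and it is a \emph{$K_q$-decomposition} if the leave is empty. A graph with such a decomposition is \emph{$K_q$-divisible}: its degrees are divisible by $q-1$ and its number of edges by $\binom q2$. Wilson~\cite{W75} proved the converse for large complete graphs. A vertex $v$ lies in at most $\lfloor d_G(v)/(q-1)\rfloor$ members of a packing, so every $K_q$-packing of $G$ has size at most
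$$J_q(G)=\Big\lfloor\frac1q\sum_{v\in V(G)}\Big\lfloor\frac{d_G(v)}{q-1}\Big\rfloor\Big\rfloor .$$
This is the Johnson bound, and it plays the role of $\lfloor\delta(G)/2\rfloor$. A packing of this size leaves at most $(q-2)n/2+q^2$ edges uncovered.

If $1/n\ll p\ll n^{-2/(q+1)}$, then whp almost all edges of $G_{n,p}$ lie in no copy of $K_q$, so the Johnson bound is far from the truth. Yuster conjectured that for triangles a leave of linear size becomes possible soon after this point. We state his conjecture without specifying the constant.

\begin{conj}[Yuster~\cite{Y}]\label{yuster}
There is a constant $C$ such that if $p\ge C\sqrt{\log n/n}$, then whp $G_{n,p}$ has a triangle packing whose leave has at most $3n$ edges.
\end{conj}

Our main result gives the exact packing number for every $q$, once $p$ exceeds $n^{-2/(q+1)}$ by a polylogarithmic factor.

\begin{thm}\label{main}
For every $q\ge3$ there is a constant $C$ such that if $p\ge n^{-2/(q+1)}\log^Cn$ and $n(1-p)\to\infty$, then whp $G\sim G_{n,p}$ has a $K_q$-packing of size $J_q(G)$.
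\end{thm}

So Conjecture~\ref{yuster} holds, with an optimal leave, apart from the power of the logarithm. We deduce Theorem~\ref{main} from the following decomposition result.

\begin{thm}\label{decomp}
For every $q\ge3$ there is a constant $C$ such that if $p\ge n^{-2/(q+1)}\log^Cn$, then whp $G\sim G_{n,p}$ has the following property. Every $K_q$-divisible graph $G'\supseteq G$ on $V(G)$ with $\Delta(G'\setminus G)\le np/\log^Cn$ has a $K_q$-decomposition.
\end{thm}

\begin{cor}\label{regular}
For every $q\ge3$ there is a constant $C$ such that the following holds. Suppose that $n^{1-2/(q+1)}\log^Cn\le d\le n/\log^Cn$, that $q-1$ divides $d$ and that $q(q-1)$ divides $nd$. Then whp a uniformly random $d$-regular graph on $n$ vertices has a $K_q$-decomposition.
\end{cor}

We now describe earlier work on the problem. The nibble method (see~\cite{FR}) gives packings which cover almost all edges when $p\gg n^{-2/(q+1)}$, but their leaves are much larger than linear. The proofs of the existence of designs by Keevash~\cite{K} and by Glock, K\"uhn, Lo and Osthus~\cite{GKLO} apply to dense random graphs, and the former allows $p\ge n^{-\alpha}$ for some small $\alpha>0$. The strongest previous results that we know of are due to Delcourt, Kelly and Postle~\cite{DKP}. For any fixed $\beta>0$, they obtained a leave of linear size when $q=3$ and $p\ge n^{-1/3+\beta}$, and when $q\ge4$ and $p\ge n^{-1/(q+0.5)+\beta}$. They also decomposed random regular graphs of these densities, which covers the degrees above the range of Corollary~\ref{regular}. Smaller densities have been reached for the fractional relaxation. Mahabaduge and Simkin~\cite{MS} found fractional triangle decompositions for $p\ge n^{-4/11+o(1)}$, and Joos and Smith~\cite{JS} for $p\ge n^{-1/2+o(1)}$.

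There is a structural reason for the gap between $n^{-1/3}$ and $n^{-1/2}$. Absorption arguments for designs are built from \emph{trades} of bounded size, where a trade is a nonempty graph with two decompositions that have no clique in common. By Euler's formula, a minimal triangle trade on $v$ vertices has at least $3v-6$ edges, and $v\ge6$. So if $p\ll n^{-4/11}$, a typical edge of $G_{n,p}$ lies in no trade of bounded size. Our proof uses trades which span the whole vertex set. We do not construct them: they come from an entropy argument, and we show that they can be rooted well enough to do the work of local gadgets. Each use of them only shrinks the leftover, so we apply them repeatedly, in the spirit of the iterative method introduced in~\cite{KKO}.

\section{Sketch of proof and organisation of the paper}\label{sketch}

The main step is to find an \emph{absorber} in $G_{n,p}$. This is a graph $A$ such that $A\cup L$ has a $K_q$-decomposition for every sufficiently sparse divisible graph $L$ which is edge-disjoint from $A$. The rest of $G_{n,p}$ can then be handled by the nibble. Our absorber is simply the union of polylogarithmically many random packings, which we call \emph{pools}. For simplicity let $q=3$.

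A \emph{flower} consists of a central triangle and one further triangle on each of its edges. Its \emph{rim} is the surrounding $6$-cycle. The argument has the following steps.
\begin{itemize}
\item[(1)] Take a random packing $T$ with slightly more than $n^{3/2}$ triangles, and choose a second decomposition $S$ of the same graph at random. There are many more packings than graphs, so $S$ and $T$ have few triangles in common. A triangle of $T$ and the three triangles of $S$ which cover it form a flower. If we remove these four triangles, then the rest of $T$ covers the rim together with the rest of $S$. So a random packing can \emph{absorb} a rim, and by symmetry it can \emph{release} one. The central triangle is not used in either operation. An entropy calculation shows that the flower is almost uniformly distributed and almost independent of the rest of $S$, even when many flowers are taken at once.
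\item[(2)] Given $L$, we solve the decomposition problem in a complete graph, allowing triangles with negative sign. We then release a rim around each negative triangle and absorb a rim around each positive one. The rims cancel in the same way as the signed triangles do. This absorbs $L$ up to $o(e(L))$ edges.
\item[(3)] The pools must be chosen before $L$ is known. We use the proof of the Kahn--Kalai conjecture to show that they contain suitable packings for Step 2, apart from $o(e(L))$ triangles. The failure probability is small enough for a union bound over $L$.
\item[(4)] The new leftover is smaller than $L$, but it may have vertices of large degree. We reduce these degrees using further pools and then repeat. After $O(\log n)$ rounds nothing is left.
\end{itemize}
Starting from a signed solution is an idea from~\cite{K}. Representing a pair by a clique with that pair removed, and finding an absorber in $G_{n,p}$ by means of spread measures, are ideas from~\cite{DKP}.

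Section~\ref{spread} contains the tools for Step 3. We carry out Step 1 in Section~\ref{exchange} and Step 2 in Section~\ref{shrink}. In Section~\ref{absorbing} we deal with Step 4 and construct the absorber. The results stated in the introduction are deduced in Section~\ref{completing}.

\section{Notation}\label{notation}

Throughout, $q\ge3$ is fixed, $n$ is sufficiently large, $V=[n]$, and
$$m=\binom q2,\qquad\lambda=\log n,\qquad p_q=n^{-2/(q+1)}.$$
Logarithms are natural and $\Ent$ denotes entropy. The constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $q$. If $p_q\le x\le1$ and $2\le j\le q$, then $n^{j-2}x^{\binom j2-1}=(nx^{(j+1)/2})^{j-2}$, and hence
\begin{equation}\label{balanced}
xn^{2-j}\le x^{\binom j2},\qquad\text{and}\qquad xn^{2-j}\le\frac{p_q}{x}\,x^{\binom j2}\quad\text{if }j\ge3.
\end{equation}

A \emph{clique} is a set of $q$ vertices, and a \emph{packing} is a set of cliques no two of which share a pair. We regard graphs as integer vectors indexed by pairs, and write $\|\cdot\|$ for the $\ell^1$-norm. Such a vector is \emph{divisible} if its sum at each vertex is divisible by $q-1$ and its total sum by $m$. We write $\partial Q$ for the complete graph on a clique $Q$, and extend $\partial$ additively to multisets of cliques. For a tuple we put $\partial(x_1,\dots,x_q)=\sum_{i<j}x_ix_j$, where a pair $xx$ counts as zero. For a finite set $X$, the random subset $X_p$ contains each element independently with probability $p$.

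We use Chernoff's bounds freely, often in the form $\Pb[Y\ge2\Ex Y+a]\le e^{-a/3}$. We also use McDiarmid's inequality: if $Y$ is a function of $k$ independent variables, and changing one of them changes $Y$ by at most $1$, then each of the events $Y\ge\Ex Y+a$ and $Y\le\Ex Y-a$ has probability at most $e^{-2a^2/k}$.

\section{Spread measures}\label{spread}

In this section we show that a random packing nearly contains a member of every sufficiently rich family of packings, simultaneously for very many families. Let $X$ be a set of size at most $n^q$.

\begin{defin}
A finite measure $\mu$ on the subsets of $X$ is \emph{$\rho$-spread} if $\mu(\{F:F\supseteq Z\})\le\rho^{|Z|}$ for every nonempty $Z\subseteq X$. For a positive integer $s$, a family $\cF$ of subsets of $X$ is \emph{$(\rho,s)$-large} if $\mu(\cF)\ge\lambda^{-s}$ for some $\rho$-spread measure $\mu$.
\end{defin}

The following lemma is a variant of the results in~\cite{ALWZ,FKNP}. Its proof is the minimal fragment argument of Park and Pham~\cite{PP}, stopped early.

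\begin{lemma}\label{fragments}
Let $\cF$ be $(\rho,s)$-large, where $\rho\lambda^8\le1$. With probability at least $1-e^{-s\lfloor\lambda^3\rfloor}$ there is an $F\in\cF$ with $|F\setminus X_{\rho\lambda^8}|<s$.
\end{lemma}

\begin{proof}
Let $\cH$ be a family of subsets of $X$ of size at most $h$, and let $W=X_{\rho\lambda^3}$. For each $H\in\cH$ choose $H'\in\cH$ with $H'\subseteq H\cup W$ so that $T=H'\setminus W$ is as small as possible. Note that $T\subseteq H$. Let $\cU$ be the family of those sets $T$ which have size greater than $h/2$, and let $\cH'$ be the family of the others.

The set $W\cup T$ contains a member of $\cH$, and by minimality every such member contains $T$. So each subset of $X$ arises as $W\cup T$ from at most $2^h$ pairs $(W,T)$. Moreover, $\Pb[W=W_0]\rho^{|T|}\le\Pb[W=W_0\cup T]\lambda^{-3|T|}$ whenever $W_0\cap T=\emptyset$. Hence
$$\Ex\sum_{T\in\cU}\rho^{|T|}\le(2\lambda^{-3/2})^h.$$

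Start with $\cH=\cF$ and $h=|X|$. As long as $h\ge s$, apply this step with a new independent set $W$, and replace $(\cH,h)$ by $(\cH',h/2)$. There are at most $\lambda^2$ steps. If the final family is empty, then every member of $\cF$ contains a member of one of the families $\cU$. In this case the sum of $\rho^{|T|}$ over all these families is at least $\lambda^{-s}$. By Markov's inequality this has probability at most $2(2\lambda^{-3/2})^s\lambda^s\le e^{-s}$. Otherwise, some $F\in\cF$ has fewer than $s$ elements outside the union of the sets $W$. The lemma follows by making $\lfloor\lambda^3\rfloor$ independent attempts.
\end{proof}

For a union of small independent pieces, spreadness can be checked locally.

\begin{lemma}\label{pieces}
Let $H$ be the union of independent random sets $H_1,\dots,H_k\subseteq X$, each of size at most $m$. Suppose that
$$w(Y):=\sum_i\Pb[Y\subseteq H_i]\le\rho^{|Y|}$$
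for every nonempty $Y\subseteq X$. Then there is an event $\cE$ of probability at least $1-1/n$ such that $\Pb[\cE\text{ and }Z\subseteq H]\le(\rho\lambda^{2m+1})^{|Z|}$ for every $Z\subseteq X$.
\end{lemma}

\begin{proof}
If $Z\subseteq H$, then $Z$ has a partition whose parts lie in distinct sets $H_i$. So
\begin{equation}\label{partitions}
\Pb[Z\subseteq H]\le\sum_{\mathcal P}\prod_{Y\in\mathcal P}w(Y)\le(|Z|\rho)^{|Z|},
\end{equation}
where $\mathcal P$ runs over the partitions of $Z$. For $x\in X$, let $\Lambda_x(Z)$ be the sum of $w(Y)\rho^{-|Y|}$ over all $Y$ with $x\in Y\subseteq Z\cup\{x\}$. Put $r=\lceil\lambda\rceil$. By~(\ref{partitions}),
$$\Ex\Lambda_x(H)^r\le(mr)^{mr}\sum_{Y_1,\dots,Y_r\ni x}\ \prod_{i=1}^rw(Y_i)\rho^{-|S_i|},$$
where $S_i=Y_i\cap(\{x\}\cup Y_1\cup\dots\cup Y_{i-1})$ and only sets of size at most $m$ contribute. Given $Y_1,\dots,Y_{i-1}$, there are at most $(mr)^m$ possibilities for $S_i$. For each of them, $\sum_{Y\supseteq S_i}w(Y)\le2^mw(S_i)\le2^m\rho^{|S_i|}$. Thus $\Ex\Lambda_x(H)^r\le(2^m(mr)^{2m})^r$.

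Let $\cE$ be the event that $\Lambda_x(H)\le\lambda^{2m+1}$ for all $x$. By Markov's inequality $\Pb[\cE]\ge1-1/n$. If $\cE$ and $Z\subseteq H$ can hold together, then $\Lambda_x(Z)\le\lambda^{2m+1}$ for all $x$. Now generate the partitions in~(\ref{partitions}) by repeatedly choosing the part which contains the first remaining element. This shows that the sum there is at most $\rho^{|Z|}\lambda^{(2m+1)|Z|}$.
\end{proof}

We will use the following consequence. If with probability at least $1/10$ the set $H$ contains a member of $\cF$, then $\cF$ is $(\rho\lambda^{2m+1},s)$-large for every $s$. Indeed, on $\cE$ choose such a member when one exists, and consider its distribution.

\begin{defin}
A \emph{task} is a pair $(\cF,s)$, where $\cF$ is a family of packings on $V$ and $s$ is a positive integer. A set $\cA$ of cliques \emph{solves} this task if $|F\setminus\cA|<s$ for some $F\in\cF$. A \emph{$\rho$-list} is a set of tasks $(\cF,s)$ in which each $\cF$ is $(\rho,s)$-large and each value of $s$ occurs at most $\exp(s\lambda^{5/2})$ times. We say that $\cA$ solves a list if it solves all of its tasks.
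\end{defin}

By Lemma~\ref{fragments}, a binomial random set of cliques solves a given list whp. However, it is not a packing. We deal with this by a coupling argument in the style of McDiarmid~\cite{McD}.

\begin{lemma}\label{pools}
Let $k\le\lambda^3$. For each $i\in[k]$ let $\fL_i$ be a $\rho_i$-list, and put $x_i=\rho_in^{q-2}\lambda^{m+9}$. Suppose that $x_i\ge p_q$ for all $i$ and that $x:=\sum_ix_i\le1$. Then there are random packings $\cA_1,\dots,\cA_k$, which are edge-disjoint from each other, such that the following hold.
\begin{itemize}
\item[\rm(i)] Whp $\cA_i$ solves $\fL_i$ for every $i$.
\item[\rm(ii)] Whp any two degrees in $\sum_i\partial\cA_i$ differ by $O(\lambda\sqrt{nx})$.
\item[\rm(iii)] Let $\emptyset\ne I\subseteq[k]$ and $\lambda^{2m+9}\sum_{i\in I}x_i\le p\le1$. If $\sum_{i\in I}\partial\cA_i$ belongs to a family $\mathcal G$ of graphs with probability at least $1/10$, then whp $G_{n,p}$ contains a member of $\mathcal G$.
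\end{itemize}
\end{lemma}

\begin{proof}
Put $r=\lceil\lambda\rceil$. An \emph{item} is a pair $(i,Q)$, where $i\in[k]$ and $Q$ is a clique. Mark each item independently with probability $\rho_i\lambda^8r^m\le x_in^{2-q}$. The expected number of marked items containing a given pair of vertices is at most $1$. So whp every pair lies in at most $r$ marked items. If this fails, let all the $\cA_i$ be empty. Otherwise, let each pair independently \emph{approve} at most one of the marked items containing it, each with probability exactly $1/r$. Put $Q$ into $\cA_i$ if $(i,Q)$ is approved by all of its $m$ pairs. No pair is then used twice.

(i) Consider a second model, in which each pair approves each marked item containing it independently with probability $1/r$. In this model $\cA_i$ is a binomial random set of cliques of density $\rho_i\lambda^8$. Fix a task of $\fL_i$ and a marking in which every pair lies in at most $r$ marked items. We pass from the second model to the first, one pair $e$ at a time.

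Condition on the decisions of all the other pairs. A packing has at most one clique containing $e$. So either the task is solved whatever $e$ does, or it is solved precisely when $e$ approves at least one of $a$ particular items, for some $a\ge0$. In the latter case the probability of success changes from $1-(1-1/r)^a$ to $a/r$, so it does not decrease. Hence (i) follows from Lemma~\ref{fragments} and a union bound over all tasks.

(ii) The expected number of marked items at a vertex is the same for all vertices and is at most $nx$. Whp all these numbers are within $\lambda\sqrt{nx}$ of their mean. Given such a marking, with at most $r$ marked items on each pair, each marked item is used with probability $r^{-m}$. The number used at a given vertex depends on the decisions of $O(nx)$ pairs, each of which affects it by at most $1$. Now apply McDiarmid's inequality.

(iii) Put $y=\sum_{i\in I}x_i$. We apply Lemma~\ref{pieces} to the set of pairs, with one piece for each item $(i,Q)$ with $i\in I$. This piece is $\partial Q$ if the item is marked, and is empty otherwise. If a set $Y$ of pairs spans $j\le q$ vertices, then $w(Y)\le yn^{2-j}\le y^{|Y|}$ by~(\ref{balanced}). So $\mathcal G$ is $(y\lambda^{2m+1},1)$-large, and Lemma~\ref{fragments} applies.
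\end{proof}

\section{Exchanging cliques}\label{exchange}

In Sections~\ref{exchange}--\ref{absorbing} we fix an integer $\tau$ and put
$$\sigma=\frac{q(q-1)\tau}{n-1},\qquad\rho=\lambda\sigma n^{2-q},\qquad\tau'=\lfloor\tau/\lambda^2\rfloor.$$
Thus a packing of $n\tau$ cliques forms a graph of density $\sigma$. We assume that
\begin{equation}\label{sigma}
\lambda^8p_q\le\sigma\le\lambda^{-C_1},
\end{equation}
where $C_1$ is a large constant. None of the implicit constants below depends on $C_1$. So we may assume that each expression of the form $\sigma\lambda^{O(1)}$ which occurs is at most $\lambda^{-3}$. Note also that $\tau\ge\sqrt n$.

\begin{defin}
A \emph{flower} with \emph{root} $v$ consists of a \emph{centre} $(x_1,\dots,x_q)\in V^q$ with $x_1=v$, and a \emph{label} $y_{ij}\in V^{q-2}$ for all $i<j$. Its \emph{petals} are the $m$ tuples $(x_i,x_j,y_{ij})$, and its \emph{rim} is
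$$\sum_{i<j}\partial(x_i,x_j,y_{ij})-\partial(x_1,\dots,x_q).$$
A \emph{bouquet} $c$ is a sequence of flowers, and $W(c)$ is the sum of their rims. A sequence of roots is \emph{admissible} if no vertex occurs in it more than $\tau'$ times.
\end{defin}

The next lemma is the key statement of the paper. Informally, it says that a random bouquet has a good chance of lying between two spread packings.

\begin{lemma}\label{key}
Let $(v_1,\dots,v_k)$ be admissible, where $k\ge1$. Let $\Omega$ be the set of bouquets with these roots and let $\Omega_0$ be the set of their sequences of centres. There is a measure $\mu$ of total mass $e^{-O(k/\lambda)}$ on triples $(c,\cS,\cT)$, where $c\in\Omega$ and $\cS,\cT$ are packings, such that the following hold for all $c_0\in\Omega$, all $z\in\Omega_0$ and every (possibly empty) set $Z$ of cliques.
\begin{itemize}
\item[\rm(i)] $\|W(c)+\partial\cS-\partial\cT\|\le mk/\lambda$ on the support of $\mu$.
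\item[\rm(ii)] $\mu(c=c_0,\ Z\subseteq\cS)\le\rho^{|Z|}/|\Omega|$.
\item[\rm(iii)] $\mu(c\text{ has centres }z,\ Z\subseteq\cT)\le\rho^{|Z|}/|\Omega_0|$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\varepsilon=\lambda^{-4}$, $N=\binom{n-1}{q-1}$ and $M=N\sigma^m$. An \emph{array} assigns a clique $T_{v,j}\ni v$ to each cell $(v,j)\in V\times[\tau]$, subject to two rules. The $n\tau$ cliques must be edge-disjoint, and each vertex $u$ may lie in at most $\tau/\varepsilon$ cliques $T_{v,j}$ with $v\ne u$. The cells with a given $j$ form a \emph{row}, and those with a given $v$ form a \emph{column}.

Suppose that some cells have been filled according to these rules. The resulting graph has maximum degree $O(\tau/\varepsilon)=O(\varepsilon n)$, and only $O(\varepsilon n)$ vertices have reached the limit in the second rule. So any further cell can be filled in $(1-O(\varepsilon))N$ ways. Let $T$ be a uniformly random array. It follows that $\Ent(T)\ge n\tau(\log N-O(\varepsilon))$, and that for every $a$,
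\begin{equation}\label{cells}
\Pb[a\text{ given cells contain given cliques}]\le\big((1+O(\varepsilon))/N\big)^a.
\end{equation}
A given clique can only occur in $q$ columns. So the set of cliques of $T$ has a $\rho_0$-spread distribution, where
$$\rho_0=(1+O(\varepsilon))\frac{q\tau}N=(1+O(\varepsilon))\frac{\sigma}{\binom{n-2}{q-2}}\le\rho.$$
Similarly, the cliques in $i$ given rows have a $\rho_0i/\tau$-spread distribution.

Let $\Gamma=\partial T$. Given $\Gamma$, choose an array $S$ with $\partial S=\Gamma$ uniformly at random and independently of $T$. Then $S$ is also a uniformly random array.
\medskip

\noindent\textbf{Claim 1:} \emph{Let $v\in V$ and $\varepsilon\tau\le i\le\tau$. In the graph formed by $i$ given rows of $T$, the expected number of copies of $K_q$ containing $v$ is at most $(1+O(\varepsilon))(i/\tau)^mM$. The expected number of these copies which have two edges in a single clique of $T$ is $O(\varepsilon M)$.}
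\medskip

\noindent Put $y=\sigma i/\tau$, so that $p_q/y\le\varepsilon$ by~(\ref{sigma}). If a clique $Q$ spans such a copy, then its edges are partitioned by its intersections with cliques from these rows. There are $O(1)$ possible partitions. By spreadness, one in which the intersections have $j_1,j_2,\dots$ vertices occurs with probability at most $\prod_a(\rho_0i/\tau)\binom{n-j_a}{q-j_a}$. A factor with $j_a=2$ equals $(1+O(\varepsilon))y$. By~(\ref{balanced}), a factor with $j_a\ge3$ is $O(\varepsilon y^{\binom{j_a}2})$. Since $\sum_a\binom{j_a}2=m$, the claim follows by summing over the $N$ choices of $Q$.
\medskip

\noindent\textbf{Claim 2:} \emph{Let $I$ be a set of cells in the first $\tau'$ rows, and let $T_I$ be the restriction of $T$ to $I$. Then $\Ent(T_I\mid\Gamma)\ge|I|(\log M-O(\lambda^{-2}))$.}
\medskip

\noindent The graph $\Gamma$ has $mn\tau=\sigma\binom n2$ edges, so $\Ent(\Gamma)\le mn\tau\log(e/\sigma)$. Hence
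\begin{equation}\label{total}
\Ent(T\mid\Gamma)\ge n\tau(\log M-m-O(\varepsilon)).
\end{equation}
Reveal the rows in order. When $i$ rows remain, the graph which they form is determined by $\Gamma$ and the earlier rows. The next entry of column $v$ is a copy of $K_q$ in this graph containing $v$. We apply Claim 1 (with $\lceil\varepsilon\tau\rceil$ rows if $i$ is smaller than this) and Jensen's inequality. This shows that, given $\Gamma$ and the first $\tau'$ rows, the other rows have entropy at most
$$n\sum_{i=1}^{\tau-\tau'}\Big(\log M+m\log\frac{\max\{i,\lceil\varepsilon\tau\rceil\}}\tau+O(\varepsilon)\Big).$$
We have $\sum_{i=1}^\tau\log(i/\tau)=-\tau+O(\log\tau)$. Taking the maximum changes this sum by $O(\varepsilon\tau)$, and omitting its last $\tau'$ terms changes it by $O(\tau'^2/\tau)=O(\varepsilon\tau)$. So the displayed expression equals $n(\tau-\tau')\log M-mn\tau+O(\varepsilon n\tau)$. Comparing with~(\ref{total}), we see that given $\Gamma$ the first $\tau'$ rows have entropy at least $n\tau'(\log M-O(\lambda^{-2}))$.

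The value of $\Ent(T_I\mid\Gamma)$ does not change if we move $I$ by a permutation of $V$, or by permutations of the first $\tau'$ cells within each column. A random image of $I$ under these operations contains each cell in the first $\tau'$ rows with probability $|I|/(n\tau')$. So the claim follows from Shearer's inequality~\cite{CGFS}.
\medskip

Since the roots are admissible, we can fix a set $I$ of $k$ distinct cells in the first $\tau'$ rows, the $a$th of which lies in column $v_a$. We define a random bouquet $c\in\Omega$ as follows. The $a$th centre is the clique of $T$ in the $a$th cell, with $v_a$ first and the other vertices in random order. The petal on an edge of a centre is the clique of $S$ which contains this edge, again with the vertices of the label in random order. Let $\cT$ consist of the cliques of $T$ which are not centres, and let $\cS$ consist of the cliques of $S$ which are not petals. Define $\kappa$ so that $mk-\kappa$ distinct cliques occur as petals. As $\partial S=\partial T$, we have
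\begin{equation}\label{identity}
\|W(c)+\partial\cS-\partial\cT\|=m\kappa.
\end{equation}

\noindent\textbf{Claim 3:} \emph{$\Ex\kappa=O(k/\lambda^2)$.}
\medskip

\noindent Let $Q$ be the clique of $T$ in a fixed cell $(v,j)\in I$. It suffices to show that with probability $1-O(\lambda^{-2})$, no petal on an edge of $Q$ contains a second edge of a centre. Put $\beta(Q)=1$ if two edges of $Q$ lie in a single clique of $S$, and $\beta(Q)=0$ otherwise. Jensen's inequality gives
$$\Ent(Q\mid S)+\Ex\beta(Q)\le\Ex\log\sum_{Q'}e^{\beta(Q')}\le\log M+O(\varepsilon).$$
Here $Q'$ runs over the copies of $K_q$ in $\Gamma$ which contain $v$, and we have applied Claim 1 to $S$. But $\Ent(Q\mid S)=\Ent(Q\mid\Gamma)\ge\log M-O(\lambda^{-2})$ by Claim 2. So $\Ex\beta(Q)=O(\lambda^{-2})$.

Now condition on $S$, on $Q$ and on the unordered set of cliques in each column of $T$. At most $m^2$ other cliques of $T$ share an edge with a petal on $Q$. The orders of the columns are still uniformly random, subject to the position of $Q$. So each of these cliques occupies a cell of $I$ with probability at most $\tau'/(\tau-1)$. This proves the claim.
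\medskip

Let $\pi$ be the conditional probability, given $\Gamma$, of the value which $T_I$ actually takes. Put $U=-\log(M^k\pi)$, and write $U^+$ and $U^-$ for its positive and negative parts.
\medskip

\noindent\textbf{Claim 4:} \emph{$\Ex U^-=O(k/\lambda)$.}
\medskip

\noindent First note that if a random variable $R$ satisfies $\Ex e^R\le1+\eta$ and $\Ex R\ge-\eta$, then $\Ex(R^+)^2\le2\Ex(e^R-1-R)\le4\eta$, and so $\Ex R^+\le2\sqrt\eta$. Let $M_v$ be the number of copies of $K_q$ in $\Gamma$ containing $v$. Write $U=U_0+\sum_{a=1}^kU_a$, where $U_a=\log(M_{v_a}/M)$ and $U_0=-\log(\pi\prod_aM_{v_a})$.

For $a\ge1$, Claim 1 gives $\Ex e^{U_a}\le1+O(\varepsilon)$, and Claim 2 for a single cell gives $\Ex U_a\ge-O(\lambda^{-2})$. So $\Ex U_a^+=O(1/\lambda)$. Given $\Gamma$, there are at most $\prod_aM_{v_a}$ possible values of $T_I$, so $\Ex e^{U_0}\le1$. Claim 2 states that $\Ex U\ge-O(k/\lambda^2)$, and $\Ex U_a\le O(\varepsilon)$ for $a\ge1$. Hence $\Ex U_0\ge-O(k/\lambda^2)$, and so $\Ex U_0^+=O(\sqrt k/\lambda)$. Altogether $\Ex U^-=\Ex U^+-\Ex U=O(k/\lambda)$, as claimed.
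\medskip

Let $Y=U^-+\kappa\log(1/\rho_0)+k/\lambda$. Then $Y\ge0$, and $\Ex Y=O(k/\lambda)$ by Claims 3 and 4. Obtain $\mu$ from the distribution of $(c,\cS,\cT)$ by discarding the outcomes with $\kappa>k/\lambda$ and weighting the others by $e^{-Y}$. By Claim 3 the discarded outcomes have probability $O(1/\lambda)$. So by Jensen's inequality $\mu$ has total mass $e^{-O(k/\lambda)}$. Property (i) follows from~(\ref{identity}).

To check (ii), note that $c_0$ determines $T_I$, the set of petals and $\kappa$. Given $S$, the expectation of $e^{-U^-}$ times the indicator that $T_I$ has the prescribed value is at most $M^{-k}$. Furthermore, $S$ must contain the $mk-\kappa$ petals and $|Z|$ other prescribed cliques, which has probability at most $\rho_0^{mk-\kappa+|Z|}$. Taking the random orders into account, we obtain
$$\mu(c=c_0,\ Z\subseteq\cS)\le e^{-k/\lambda}\left(\frac{\rho_0^m}{M(q-1)!\,((q-2)!)^m}\right)^k\rho_0^{|Z|}.$$
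The expression in brackets is $(1+O(\varepsilon))n^{-(q-1)-m(q-2)}=(1+O(\varepsilon))|\Omega|^{-1/k}$. This proves (ii). Finally, by~(\ref{cells}) the left-hand side of (iii) is at most
$$e^{-k/\lambda}\left(\frac{1+O(\varepsilon)}{N(q-1)!}\right)^k\rho_0^{|Z|}\le n^{-(q-1)k}\rho^{|Z|},$$
as required.
\end{proof}

\section{Shrinking the leftover}\label{shrink}

Our aim in this section is to use a bounded number of pools to replace a sparse divisible graph $L$ by a much smaller one. We begin with a signed solution, for which we need the following classical result.

\begin{thm}[Graver and Jurkat~\cite{GJ}, Wilson~\cite{W73}]\label{integral}
On a set of at least $q+2$ vertices, every divisible integer vector is an integer combination of vectors $\partial Q$, where the $Q$ are cliques in this set.
\end{thm}

\begin{lemma}\label{signed}
Let $L$ be a divisible graph on $V$ with $\ell\ge1$ edges. There are a set $Y$ of $O(\ell)$ new vertices, disjoint $(q-2)$-sets $Y_e\subseteq Y$ for $e\in L$, and multisets $\cQ^+,\cQ^-$ of $O(\ell)$ cliques in $V\cup Y$ such that, writing $a(e)=\partial(e\cup Y_e)-e$, we have
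\begin{equation}\label{signedeq}
\sum_{e\in L}a(e)+\partial\cQ^-=\partial\cQ^+.
\end{equation}
Moreover, each member of $\cQ^+$ or $\cQ^-$ has at most one vertex in $V$, each $v\in V$ lies in $O(d_L(v))$ members, and each $y\in Y$ lies in $O(1)$ members.
\end{lemma}

\begin{proof}
Every neighbour of a vertex $v$ has degree at least $q-1$. So $qd_L(v)\le2\ell$, that is, $d_L(v)/(q-1)\le\ell/m$. List the vertices so that each $v$ appears $d_L(v)/(q-1)$ times in succession, and deal the entries cyclically into $\ell/m$ sets. This gives a multiset $\mathcal R$ of cliques such that $\partial\mathcal R$ and $L$ have the same degrees.

Give the edges of $L$ a positive sign and those of the multigraph $\partial\mathcal R$ a negative sign. Their disjoint union decomposes into closed trails along which the signs alternate. Split each such trail $v_1\dots v_{2k}$ with $k\ge3$ into $k-1$ alternating closed walks of length $4$, using the chords $v_iv_{2k+1-i}$ for $2\le i\le k-1$. Each chord is used once with each sign. A chord may be a loop.

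For every edge or chord $f=uv$ take a separate set $Y_f$ of $q-2$ new vertices. Let $a(f)$ be the sum of the complete graph on $Y_f$, all edges from $u$ to $Y_f$ and all edges from $v$ to $Y_f$. Define one \emph{piece} for each of the closed walks of length $2$ or $4$, namely the signed sum of the corresponding vectors $a(f)$. Define also one piece for each $Q\in\mathcal R$, namely the sum of $a(f)$ over its $m$ edges. The pieces add up to $\sum_{e\in L}a(e)$. Each of them is divisible, has bounded size and has no edge inside $V$.

Consider one piece, and give it $q+2$ further new vertices. For $v\in V$, the edges of the piece at $v$ define an integer vector on its new vertices whose sum is divisible by $q-1$. Such a vector is an integer combination of indicator vectors of $(q-1)$-sets. So we can cancel all edges at $v$ by signed cliques which consist of $v$ and $q-1$ new vertices. Having done this for each $v$, we apply Theorem~\ref{integral} to what remains. There are only $O(1)$ isomorphism types of piece, so each piece needs $O(1)$ signed cliques. Let $\cQ^+$ and $\cQ^-$ consist of all the positive and negative cliques respectively. Each new vertex lies in at most two pieces and each $v\in V$ in $O(d_L(v))$ pieces, which gives the required bounds.
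\end{proof}

Put $\rho_1=\rho\lambda^{2m+1}$.

\begin{lemma}\label{contract}
There are a constant $k_1=k_1(q)$ and a $\rho_1$-list $\fL_1$ with the following property. Let $L$ be a divisible graph on $V$ with $\Delta(L)\le\tau/\lambda^3$. Let $\cA_1,\dots,\cA_{k_1}$ be packings which solve $\fL_1$ and are edge-disjoint from each other and from $L$. Then $L+\sum_i\partial\cA_i$ has a $K_q$-packing whose leave has $O(e(L)/\sqrt\lambda)$ edges.
\end{lemma}

\begin{proof}
We may assume that $\ell=e(L)\ge1$. Put $s=\lceil\ell/\lambda\rceil$. We describe a procedure which uses $O(1)$ tasks $(\cF,s)$, each solved by a different $\cA_i$, and we define $\fL_1$ at the end.

Apply Lemma~\ref{signed}. Order the vertices of each member of $\cQ^+$ and $\cQ^-$, putting its vertex in $V$ first if it has one. Partition $\cQ^+$ into $O(1)$ \emph{positive classes} and $\cQ^-$ into $O(1)$ \emph{negative classes}, so that no two members of a class share a vertex of $Y$. Call the edges of the multigraph $\partial\cQ^+$ \emph{slots}. Each slot belongs to one member of $\cQ^+$. By~(\ref{signedeq}), we can also identify the slots with the edges of the graphs $a(e)$ and of the members of $\cQ^-$.

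An \emph{assignment} $\omega$ gives each $y\in Y$ an image in $V$, and gives each slot a label in $V^{q-2}$. We put $\omega(v)=v$ for $v\in V$. For a slot $f=xy$, let
$$W_f=\partial(\omega(x),\omega(y),\omega(f))-\omega(x)\omega(y).$$
Each member of $\cQ^+$ or $\cQ^-$ becomes a flower, whose rim is the sum of $W_f$ over its slots. So each class $j$ becomes a bouquet $c_j$, and for every assignment we have
\begin{equation}\label{cancel}
\sum_{e\in L}\sum_{f\in a(e)}W_f+\sum_{j\text{ negative}}W(c_j)=\sum_{j\text{ positive}}W(c_j).
\end{equation}

Fix a measure $\mu$ as in Lemma~\ref{key} for every admissible sequence of roots. Choose $K=O(\ell/\lambda)$ so that all the measures for sequences whose length is the size of a class have mass at least $e^{-K}$. For such a sequence, call $c_0\in\Omega$ \emph{good} if $|\Omega|\mu(c=c_0)\ge e^{-K}/2$. Call $z\in\Omega_0$ \emph{good} if $|\Omega_0|\mu(c\text{ has centres }z)\ge e^{-K}/2$. In both cases the left-hand side is at most $1$ and has average at least $e^{-K}$. So the proportion of good elements is at least $e^{-K}/(2-e^{-K})\ge e^{-2K}$. The \emph{distance} between two elements of $\Omega$, or of $\Omega_0$, is the number of flowers in which they differ. By McDiarmid's inequality, if there are $k$ flowers then a uniformly random element has expected distance at most $\sqrt{Kk}$ from the set of good elements.

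We now define the \emph{cost} of a class under $\omega$. If its roots are not admissible, the cost is the size of the class. Otherwise, the cost of a positive class $j$ is the distance from $c_j$ to the nearest good bouquet, and the cost of a negative class is the distance from its sequence of centres to the nearest good one. Let $\Phi(\omega)$ be the total cost. Changing the label of one slot changes $\Phi$ by at most $1$.

Let $\omega$ be uniformly random. In any class, a given vertex is a root $O(\Delta(L))$ times as a vertex of $V$, and a binomial number of times, with mean $O(\ell/n)=O(\Delta(L))$, as an image. So the roots are admissible with probability at least $1-1/n$. Given its roots, each $c_j$ is uniformly distributed, by the choice of the classes. Hence
$$\Ex\Phi=O(\ell/\sqrt\lambda).$$
We will fix $\omega$ in $O(1)$ stages, keeping the conditional expectation of $\Phi$ of this order.
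\medskip

\noindent\textbf{Step 1:} \emph{Covering $L$.} Reveal $\omega$ on the sets $Y_e$ and on the slots of the graphs $a(e)$. Suppose that the ends of $e$, the images of the vertices of $Y_e$ and the entries of the labels on $a(e)$ are all distinct. In this case let $H_e$ be the set of the $m-1$ petals on the slots of $a(e)$. This is a packing, and
\begin{equation}\label{coveredge}
e+\partial H_e=\partial(e\cup\omega(Y_e))+\sum_{f\in a(e)}W_f.
\end{equation}
Otherwise let $H_e=\emptyset$. The sets $H_e$ are independent.

We check the hypothesis of Lemma~\ref{pieces}. Let $Z$ be a set of $t$ cliques, where $1\le t<m$. There are $O(1)$ ways to choose which edges of $K_q$ minus an edge correspond to the members of $Z$, and which vertices of these members are the images of the ends. Suppose that the chosen edges span $j$ vertices, $r$ of which are ends of $e$. The number of compatible edges $e\in L$ is at most $\sigma n^2$, $\sigma n$ or $1$ according as $r$ is $0$, $1$ or $2$. For each of them the choice is realised with probability $O(n^{r-j}n^{(2-q)t})$. If $r\le1$, then $\sigma n^{2-j}\le\sigma^t$ by~(\ref{balanced}). If $r=2$, then $t\le\binom j2-1$, and so $n^{2-j}\le\sigma^t$. Thus $w(Z)=O((\sigma n^{2-q})^t)\le\rho^t$.

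Call $e$ \emph{spoiled} if $H_e$ is empty or shares an edge with some other $H_{e'}$. This has probability $O(1/n+\rho n^{q-2})\le\lambda^{-2}$. So with probability at least $1/3$, at most $\ell/\lambda$ edges are spoiled and the conditional expectation of $\Phi$ is at most $2\Ex\Phi$. For each such outcome, let $F$ be the union of the sets $H_e$ over all unspoiled $e$. By Lemma~\ref{pieces}, these packings $F$ form a $(\rho_1,s)$-large family. This is our first task. Take a packing $F$ which $\cA_1$ contains up to fewer than $s$ cliques, and fix an outcome which gives rise to it. Then fix the images of the other vertices of $Y$ without increasing the conditional expectation of $\Phi$. All roots and centres are now determined.
\medskip

\noindent\textbf{Step 2:} \emph{Releasing rims.} Consider the negative classes $j$ in turn. If the roots of class $j$ are not admissible, put $\cS_j=\cT_j=\emptyset$ and fix its labels without increasing the conditional expectation of $\Phi$. Otherwise, let $z$ be a good sequence of centres nearest to that of $c_j$. Let $\mu_z$ be $|\Omega_0|$ times the restriction of $\mu$ to triples with centres $z$. It has mass at least $e^{-K}/2$. By Lemma~\ref{key}(iii), the measure which $\mu_z$ induces on $\cT$ is $\rho$-spread. By Lemma~\ref{key}(ii) with $Z=\emptyset$, the measure which it induces on the vector $y$ of labels is at most the uniform probability measure.

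Let $\varphi(y)$ be the conditional expectation of $\Phi$ if we give the slots of class $j$ the labels $y$. Its average $\overline\varphi$ is the current conditional expectation. Call $y$ \emph{bad} if $\varphi(y)>16\overline\varphi+\sqrt{mKk}$, where $k$ is the size of the class. By the inequalities of Markov and McDiarmid, the proportion of bad vectors is at most $\min\{1/16,e^{-2K}\}\le e^{-K}/4$. So the triples whose labels are not bad have $\mu_z$-measure at least $e^{-K}/4\ge\lambda^{-s}$. The packings $\cT$ which occur in such triples in the support of $\mu_z$ therefore form a $(\rho,s)$-large family. This is our next task. A new pool contains one of these packings, say $\cT_j$, up to fewer than $s$ cliques. Take a corresponding triple, call its other packing $\cS_j$, and give its labels to the slots of class $j$.

After this step $\omega$ is completely determined, and $\Phi(\omega)=O(\ell/\sqrt\lambda)$.
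\medskip

\noindent\textbf{Step 3:} \emph{Absorbing rims.} Consider a positive class $j$. If its roots are not admissible, put $\cS_j=\cT_j=\emptyset$. Otherwise, let $c_0$ be a good bouquet nearest to $c_j$. By Lemma~\ref{key}(ii), the packings $\cS$ which occur with $c_0$ in the support of $\mu$ form a $(\rho,s)$-large family. This gives one more task. A new pool contains one of these packings, say $\cS_j$, up to fewer than $s$ cliques. Choose $\cT_j$ so that $(c_0,\cS_j,\cT_j)$ lies in the support of $\mu$.
\medskip

By Lemma~\ref{key}(i) and the definition of the cost, every class satisfies
$$\|W(c_j)+\partial\cS_j-\partial\cT_j\|=O(\ell/\lambda+\Phi(\omega))=O(\ell/\sqrt\lambda).$$
Let $\mathcal B$ be the multiset formed by $F$, the $\cT_j$ for negative $j$ and the $\cS_j$ for positive $j$. Let $\mathcal D$ be the multiset formed by the cliques $e\cup\omega(Y_e)$ for unspoiled $e$, the $\cS_j$ for negative $j$ and the $\cT_j$ for positive $j$. Together with~(\ref{cancel}) and~(\ref{coveredge}), the last estimate gives
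$$\|L+\partial\mathcal B-\partial\mathcal D\|=O(\ell/\sqrt\lambda).$$
Since $s-1\le\ell/\lambda$, this still holds after we delete from $\mathcal B$ the cliques which are missing from their pools. Now $L+\partial\mathcal B$ is a subgraph of $L+\sum_i\partial\cA_i$. As long as $L+\partial\mathcal B-\partial\mathcal D$ has a negative entry, delete from $\mathcal D$ a clique which contains that pair. This takes $O(\ell/\sqrt\lambda)$ deletions. What remains of $\mathcal D$, together with the cliques of the pools which are not in $\mathcal B$, is the required packing.

It remains to define $\fL_1$. Make all the arbitrary choices above according to rules fixed in advance. Then each task is determined by $L$, the current stage and the part of $\omega$ fixed so far, without reference to the pools. Let $\fL_1$ consist of the tasks for all possible values of these data. A given $s$ occurs only for $\ell\le s\lambda$, and so at most $n^{O(s\lambda)}\le\exp(s\lambda^{5/2})$ times. Thus $\fL_1$ is a $\rho_1$-list.
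\end{proof}

\section{Constructing the absorber}\label{absorbing}

We cannot yet iterate Lemma~\ref{contract}, since it gives no useful bound on the degrees of the leave. However, the new edges of the leave lie in the pools, and these are locally sparse. Put
$$p'=\sigma\lambda^{5m+22},\qquad b=\lfloor\tau/\lambda^5\rfloor,\qquad\Delta_0=\frac{b^2}{8np'}.$$
Note that $\sigma n/\lambda^{O(1)}\le\Delta_0\le b/\lambda^5$. Call a graph on $V$ \emph{thin} if
\begin{itemize}
\item[(a)] for $2\le j\le q-1$, any $j$ vertices have at most $2n(p')^j+\lambda^2$ common neighbours, and
\item[(b)] every set of $u$ vertices spans at most $u(up'+\lambda^2)$ edges.
\end{itemize}
Subgraphs of thin graphs are thin, and by Chernoff's bound $G_{n,p'}$ is whp thin.

\begin{lemma}\label{degrees}
There are $k_2=O(\lambda)$, a number $\rho_2$ with $\rho\le\rho_2\le\rho\lambda^{O(1)}$ and a $\rho_2$-list $\fL_2$ with the following property. Let $J$ be a thin graph with $e(J)\le n\Delta_0$. Let $\cA_1,\dots,\cA_{k_2}$ be packings which solve $\fL_2$ and are edge-disjoint from each other and from $J$. Then $J+\sum_i\partial\cA_i$ has a $K_q$-packing whose leave has $O(e(J))$ edges and maximum degree $O(b)$.
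\end{lemma}

\begin{proof}
Suppose that a subgraph of $J$ has $u$ vertices and minimum degree $d\ge4\lambda^2$. By (b) we have $d/4\le up'\le2n\Delta_0p'/d$, so $d\le b$. Hence $J$ is $b$-degenerate, and we can orient it so that all indegrees are at most $b$.

We cover edges of $J$ in rounds, using one pool in each round. At the start of a round, split the outneighbourhood of each vertex in the uncovered part of $J$ into \emph{blocks} of size $b$ and a remainder of size less than $b$. Let $h$ be the total size of the blocks. If $h=0$ we stop.

Otherwise, make $\lfloor b/q^3\rfloor$ independent \emph{trials} for each block. A trial chooses a uniformly random $(q-1)$-subset $S$ of the block, and a uniformly random label in $V^{q-2}$ for each pair in $S$. If the vertices of $S$ and the entries of the labels are all distinct, then the \emph{piece} of the trial consists of the $\binom{q-1}2$ cliques formed by a pair and its label. Otherwise the piece is empty.

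We again check the hypothesis of Lemma~\ref{pieces}. Let $Z$ be a set of $t$ cliques, where $1\le t\le m$. There are $O(1)$ ways to choose the pair in each of them which is to lie in $S$. Suppose that these pairs span $j\le q-1$ vertices, so that $t\le\binom j2$. By (a), these vertices lie together in at most $2n(p')^j+\lambda^2$ blocks. So the contribution of this choice to $w(Z)$ is
$$O\big((n(p')^j+\lambda^2)b^{1-j}n^{(2-q)t}\big)\le\lambda^{O(1)}\big(\sigma n^{2-j}+(\sigma n)^{1-j}\big)n^{(2-q)t}.$$
Both terms in the last bracket are at most $\sigma^{\binom j2}\le\sigma^t$, by~(\ref{balanced}) for $j$ and for $j+1$ respectively. Thus $w(Z)\le(\rho\lambda^{O(1)})^t$.

Call a trial \emph{spoiled} if its piece is empty, or its set $S$ meets that of another trial for the same block, or its piece shares an edge with another piece. This has probability at most $O(1/n)+(q-1)^2/q^3+\sigma\lambda^{O(1)}\le1/3$. Moreover, a given vertex occurs in $O(h/n)=O(\Delta_0)$ labels on average. So with probability at least $1/4$, at least half of the trials are unspoiled and no vertex occurs in more than $b/\lambda^2$ labels. For each such outcome, take the union of the pieces of the unspoiled trials. By Lemma~\ref{pieces}, these packings form a $(\rho_2,s)$-large family $\cF$, where $s=\lceil h/\lambda\rceil$ and $\rho_2=\rho\lambda^{O(1)}$. The task $(\cF,s)$ is determined by the blocks, for which there are at most $n^h$ possibilities. So all tasks which can arise in this way form a $\rho_2$-list $\fL_2$.

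The pool for the current round solves this task. So for one of the above outcomes it contains the whole pieces of $\Omega(h)-h/\lambda=\Omega(h)$ unspoiled trials. Consider one of these trials, and let $v$ be the vertex to which its block belongs. We add the clique $S\cup\{v\}$ to our packing. It consists of $q-1$ edges of $J$ and one edge from each clique of the piece. The other edges of these cliques go into the leave. All unaffected cliques of the pool are added to the packing.

At the start of the round, the outdegrees which are at least $b$ sum to at most $2h$. The round reduces this sum by $\Omega(h)$. So we stop after $O(\lambda)$ rounds, and we then add any unused pools to the packing. Each covered edge of $J$ has contributed $O(1)$ edges to the leave, so the leave has $O(e(J))$ edges. Finally, consider a vertex. It lies in at most $2b$ uncovered edges of $J$. It lies in at most $b$ of the sets $S$ that were used, as its indegree is at most $b$, and in $O(b/\lambda)$ labels. So its degree in the leave is $O(b)$.
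\end{proof}

We can now alternate between Lemmas~\ref{contract} and~\ref{degrees}.

\begin{thm}\label{absorber}
There is a constant $C_0=C_0(q)$ such that if $p_q\lambda^{C_0}\le p\le1$, then whp $G_{n,p}$ has a spanning subgraph $A$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\Delta(A)-\delta(A)\le n^{4/5}p$.
\item[\rm(ii)] If $L$ is a (possibly empty) divisible graph on $V$ which is edge-disjoint from $A$, and $\Delta(L)\le np/\lambda^{C_0}$, then $A\cup L$ has a $K_q$-decomposition.
\end{itemize}
\end{thm}

Note that $L$ need not be a subgraph of $G_{n,p}$.

\begin{proof}
Choose $\tau$ maximal such that $\sigma\le p\lambda^{-C_1}$. If $C_0$ is large enough, then~(\ref{sigma}) holds and $np/\lambda^{C_0}\le\Delta_0$. Let $r=\lceil3\lambda\rceil$. Apply Lemma~\ref{pools} to $rk_1$ copies of $\fL_1$ and $rk_2$ copies of $\fL_2$. This is possible as $x=\sigma\lambda^{O(1)}$. Let $A$ be the graph formed by all the pools, and let $A'$ be the graph formed by the pools for $\fL_1$.

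For the latter pools, $\lambda^{2m+9}\sum_ix_i=O(\sigma\lambda^{5m+21})\le p'$. Whp $G_{n,p'}$ has no subgraph which is not thin. So by Lemma~\ref{pools}(iii), $A'$ is thin with probability at least $9/10$. As $C_1$ is large, we have $\lambda^{2m+9}x\le p$. Since $np\ge\sqrt n$, Lemma~\ref{pools}(ii) shows that (i) holds whp. Hence with probability at least $1/2$, the graph $A'$ is thin, (i) holds and every pool solves its list. We show that (ii) then holds too. The theorem will follow from another application of Lemma~\ref{pools}(iii).

Divide the pools into $r$ groups, each with $k_1$ pools for $\fL_1$ and $k_2$ pools for $\fL_2$. Put $L_0=L$. Suppose that the union of $L$ and the first $i<r$ groups has a $K_q$-packing with leave $L_i$, where
$$e(L_i)\le2^{-i}e(L)\qquad\text{and}\qquad\Delta(L_i)\le\Delta_0+O(ib).$$
Then $L_i$ is divisible and $\Delta(L_i)\le\tau/\lambda^3$. Apply Lemma~\ref{contract} with pools from the next group, and let $L'$ be the leave. It has $O(e(L_i)/\sqrt\lambda)$ edges. The graph $J=L'\setminus L_i$ lies in $A'$, so it is thin, and $e(J)\le n\Delta_0$. Apply Lemma~\ref{degrees} to $J$ with the other pools of this group. Let $L_{i+1}$ be the union of the resulting leave and $L'\cap L_i$. Then $e(L_{i+1})=O(e(L'))\le e(L_i)/2$ and $\Delta(L_{i+1})\le\Delta(L_i)+O(b)$, so we can continue. Finally $e(L_r)\le2^{-r}n^2<1$, and so $L_r$ is empty.
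\end{proof}

\section{Completing the proof}\label{completing}

It remains to cover almost all edges outside the absorber. We use the following two results. The first is a special case of the main theorem of~\cite{KV}, and the second is a special case of~\cite[Theorem 1.2]{EGJ}.

\begin{thm}[Kim and Vu]\label{kimvu}
Let $Y$ be a multilinear polynomial of degree at most $m$, with non-negative coefficients, in at most $n^2$ independent indicator variables. Suppose that each of its partial derivatives of positive order has expectation at most $E'$. Then with probability $1-n^{-\omega(1)}$ we have $|Y-\Ex Y|\le\lambda^{2m+1}\sqrt{E'\max\{\Ex Y,E'\}}$.
\end{thm}

\begin{thm}[Ehard, Glock and Joos]\label{nibble}
Let $0<\delta<1$, let $\eta=\delta/(50m^2)$, and let $\Delta$ be sufficiently large. Let $\cH$ be an $m$-uniform hypergraph with at most $\exp(\Delta^{\eta^2})$ edges, with degrees at most $\Delta$ and with codegrees at most $\Delta^{1-\delta}$. Let $E_1,\dots,E_k$ be sets of at least $\Delta^{1+\delta}$ edges each, where $k\le\exp(\Delta^{\eta^2})$. Then $\cH$ has a matching which contains $(1\pm\Delta^{-\eta})|E_i|/\Delta$ edges of $E_i$ for every $i$.
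\end{thm}

The leave has to be much sparser than the absorber, so we cannot treat the removal of $A$ as an error term. Instead we place $A$ inside a sparse random subgraph $G_1$, and only use cliques with at most one edge in $G_1$. For such cliques it is enough to know the degrees of $A$.

\begin{proof}[Proof of Theorem~\ref{decomp}]
Let $C$ be sufficiently large compared to $C_0$ and $q$. Put
$$p_1=p/\lambda^{C_0+1},\qquad p_2=\frac{p-p_1}{1-p_1},\qquad\xi=p_1/\lambda^{C_0+1}.$$
Generate $G$ by first choosing $G_1\sim G_{n,p_1}$, and then forming $G_2$ by including each remaining pair independently with probability $p_2$. Whp $G_1$ has degrees $np_1\pm n^{4/5}p_1$ and codegrees $O(np_1^2)$, and it contains a graph $A$ as in Theorem~\ref{absorber} (with $p_1$ in place of $p$). Fix such $G_1$ and $A$, and put $B=G_1\setminus A$. All degrees of $B$ are $(\beta\pm\xi)n$ for some $0\le\beta\le2p_1$.

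Let $N_2=\binom{n-2}{q-2}$ and $\alpha=1-(m-1)p_1$. Consider the $N_2$ cliques containing a given pair $g$. Only $O(p_1^2N_2)=O(\xi N_2)$ of them contain two edges of $G_1$ other than $g$. So the degrees of $G_1$ and $B$ show that
\begin{itemize}
\item $(\alpha\pm O(\xi))N_2$ of them contain no edge of $G_1$ other than $g$, and
\item $((m-1)\beta\pm O(\xi))N_2$ of them contain exactly one such edge, with this edge in $B$.
\end{itemize}
Put $D=\alpha N_2p_2^{m-1}$ and $\theta=(m-1)\beta/(\alpha p_2)$. Then $\theta=o(1)$, and $D=\Omega(\lambda^C)$ by~(\ref{balanced}).

Define an $m$-uniform hypergraph $\cH$ whose vertices are the edges of $B\cup G_2$. It contains every copy of $K_q$ with one edge in $B$ and the others in $G_2$. It also contains each copy of $K_q$ in $G_2$ independently with probability $1-\theta$. By the above counts, each edge of $B$ has expected degree $(1\pm O(\xi/p))D$ in $\cH$. The same is true for each pair outside $G_1$, conditional on its being an edge of $G_2$.

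Let $S$ be a set of $j$ vertices, where $3\le j\le q$. Consider the cliques containing $S$ whose pairs not inside $S$ all lie in $G_2$, apart from at most one which lies in $G_1$. Their expected number is $O(n^{q-j}p^{m-\binom j2})$. The logarithm of this expression is convex in $j$, so it is largest when $j=3$ or $j=q$. For $j=q$ it is $O(1)$. For $j=3<q$ it is $O(D/(np^2))$, and in this case $np^2\ge n^{1/5}\ge D^{1/(5q)}$. So we can apply Theorem~\ref{kimvu} with $E'=O(D^{1-1/(5q)})$ to the numbers of copies of each type through a pair, and to the above count for each triple $S$. Put $\delta=1/(20q)$. Together with Chernoff's bound for the random selection, this shows that whp $\cH$ has all degrees $(1\pm O(\xi/p+D^{-\delta}))D$ and all codegrees at most $D^{1-\delta}$.

For $v\in V$, let $E_v$ be the set of edges of $\cH$ whose cliques contain $v$. Whp every vertex has degree $(1+o(1))np$ in $B\cup G_2$, and then $|E_v|=\Omega(npD)\ge(2D)^{1+\delta}$. Apply Theorem~\ref{nibble} to the sets $E_v$, with $\Delta=\max\{D,\Delta(\cH)\}$. Since $C$ is large, we have $n^q\le\exp(\Delta^{\eta^2})$ and $D^{-\eta}\le\xi/p$. As $(q-1)|E_v|$ is the sum of the degrees in $\cH$ of the edges at $v$, the matching covers all but an $O(\xi/p)$ proportion of these edges. So $G\setminus A$ has a $K_q$-packing whose leave $L_0$ satisfies $\Delta(L_0)=O(\xi n)$.

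Now let $G'$ be as in the statement, and put $L=L_0\cup(G'\setminus G)$. Then $\Delta(L)=O(\xi n)\le np_1/\lambda^{C_0}$. Also $L$ is divisible, as $G'$ and $A$ are. So $A\cup L$ has a $K_q$-decomposition, which completes our packing to a decomposition of $G'$.
\end{proof}

To deduce Theorem~\ref{main} we remove a smallest possible leave from $G_{n,p}$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C-1$ be the constant in Theorem~\ref{decomp}. Split the edges of $G$ at random into $R\sim G_{n,n^{-1/2}}$ and $G_0\sim G_{n,p-n^{-1/2}}$. Whp all degrees in $R$ are $(1+o(1))\sqrt n$. So by Theorem~\ref{decomp}, whp every divisible graph between $G_0$ and $G$ has a $K_q$-decomposition. Whp we also have that any $u$ vertices span at most $u(u/\sqrt n+\lambda^2)$ edges of $R$, and that any two disjoint sets of at least $n/\lambda$ vertices are joined by at least $n^{5/4}$ edges of $R$.

For $0\le i\le q-2$, let $V_i$ be the set of vertices whose degree in $G$ is congruent to $i$ modulo $q-1$. Fix $v$, and condition on $R$ and on the edges of $G_0$ inside $N_R(v)$. The degrees of the vertices in $N_R(v)$ are then independent. Each is a constant plus a binomial variable whose variance tends to infinity, so it has each residue with probability at least $1/q$. Hence whp every vertex has at least $\sqrt n/(2q)$ neighbours in $R$ in each $V_i$.
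\medskip

\noindent\textbf{Claim:} \emph{Let $R'$ be obtained from $R$ by deleting a graph of maximum degree $O(1)$. If $|U|$ is even and $U$ contains all but $O(1)$ vertices of $V_{q-2}$, then $R'[U]$ has a perfect matching.}
\medskip

\noindent If not, then by Tutte's theorem there is a set $S\subseteq U$ such that $R'[U\setminus S]$ has at least $|S|+2$ components. Let $T$ be the union of all of these except a largest one. Then $|T|>|S|$. Also $|T|\le3n/\lambda$, since any two disjoint sets of size at least $n/\lambda$ are joined in $R'$. Each vertex of $T$ has $\Omega(\sqrt n)$ neighbours in $S\cup T$. But this set spans only $O(|T|\sqrt n/\lambda)$ edges, a contradiction.
\medskip

Give each vertex of $V_i$ \emph{demand} $i$. Let $k<q$ be the remainder of $\sum_v\lfloor d_G(v)/(q-1)\rfloor$ modulo $q$, and raise the demand of $k$ vertices of $V_0$ to $q-1$. The total demand is $2e(G)-2mJ_q(G)$, which is even. We construct a subgraph $F$ of $R$ whose degrees equal the demands.

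First join each of the $k$ special vertices to $q-1$ vertices of $V_{q-2}$, using no vertex twice. Then for $i=q-2,\dots,1$ in turn, let $U$ be the set of vertices whose remaining demand is $i$. If $|U|$ is odd, then $i\ge2$ by parity, and we add to $U$ one vertex whose remaining demand is $i-1$. By the claim we can add to $F$ a perfect matching on $U$ which consists of unused edges of $R$. After this, all remaining demands are at most $i-1$.

The graph $G\setminus F$ contains $G_0$, is divisible and has $mJ_q(G)$ edges. So it decomposes into $J_q(G)$ copies of $K_q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{regular}]
Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS} proved the following. If $\gamma=o(1)$ and $\gamma\gg(d/n+\log n/d)^{1/3}$, then $G\sim G_{n,p}$ with $p=(1-2\gamma)d/(n-1)$ can be coupled with a random $d$-regular graph $G'$ so that $G\subseteq G'$ whp. Let $C'$ be the constant in Theorem~\ref{decomp}, and take $\gamma=\lambda^{-C'-1}$ and $C=3C'+4$. Whp $\Delta(G'\setminus G)=d-\delta(G)\le3\gamma d\le np/\lambda^{C'}$. As $G'$ is divisible, Theorem~\ref{decomp} applies.
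\end{proof}

We have made no attempt to optimise $C$. Logarithmic factors are lost in Lemmas~\ref{fragments}, \ref{pieces} and~\ref{key}, in the number of pools and in Theorem~\ref{nibble}. Already the use of $\log n$ edge-disjoint pools, each of density above $p_q$, prevents the argument from reaching the density in Conjecture~\ref{yuster}. So the correct power of the logarithm is not determined here.

\end{document}
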